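# The price of aggregating nonlinear estimators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask how much risk must be lost in combining $M$ estimators of an $n$-dimensional Gaussian mean when they are computed from the data used to combine them. For affine estimators the price is known to be of order $\log M$. For arbitrary estimators we prove that it equals $n\operatorname{erf}\big(\log M/(2\sqrt n)\big)+O(\sqrt n)$. For Lipschitz estimators, including all convex-penalized least squares fits, we prove a dimension-free oracle inequality with leading constant $1+\varepsilon$ and remainder of optimal order $\log M$. Leading constant 1 is impossible with such a remainder, even for two convex-penalized fits. Finally, tuning an arbitrary convex penalty costs order $\log n$ in the worst case.

## 1. The problem and previous results

We observe $Y=f+\xi$, where $f\in\mathbb R^n$ is unknown and $\xi\sim N(0,I_n)$. A known variance $\sigma^2$ is handled by scaling. An estimator is a measurable map $g:\mathbb R^n\to\mathbb R^n$, with risk $R(g,f)=\mathbb E\|g(Y)-f\|^2$. Given estimators $g_1,\dots,g_M$ with $M\ge2$, put $R^*(f)=\min_jR(g_j,f)$. The *price of aggregation* is

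$$\mathcal P(n,M)=\sup_{g_1,\dots,g_M}\ \inf_g\ \sup_{f:\,R^*(f)<\infty}\{R(g,f)-R^*(f)\}.$$

The benchmark $R^*$ is the risk of the candidates on the full data.

**Affine candidates.** Leung and Barron [12] obtained the price $O(\log M)$ for projections. After [7, 8], Bellec [2] obtained it for all affine estimators with bounded linear parts, using the $Q$-aggregation penalty of [6, 18]. Bellec and Yang [3] showed that tuning ridge regression costs $O(1)$. Peng [15] recently found optimal rates for convex and linear aggregation, again for affine candidates.

**Nonlinear candidates.** The best general result I know is that of Bellec and Zhang [4], who select among $L$-Lipschitz estimators by Stein's unbiased risk estimate. At confidence $1-\alpha$, their bound on the excess of $\|g(Y)-f\|$ contains the term $(s^*M/\alpha)^{1/4}$, where $s^*$ can be of order $L^2n$. It is thus polynomial in $M$, $n$ and $1/\alpha$.

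Other results need more structure or change the benchmark:

- The preprint [20] treats finite-dimensional families and averaging under regularity assumptions.
- The bounds in [1] allow arbitrary estimators, but pay for approximating them by linear spaces.
- Sample cloning [14, 19] competes with candidates run on noisier data, whose risk can be much larger than $R^*$.
- Optimal tuning of the Lasso is proved in [13] for Gaussian random designs.

To my knowledge, it was open what the price is for arbitrary estimators, and whether $\log M$ is attainable for Lipschitz ones. We answer both questions.

## 2. Results

The letters $c,C$ denote positive absolute constants.

**Theorem 1 (arbitrary estimators).** For all $n\ge1$ and $M\ge2$,

$$\Big|\mathcal P(n,M)-n\operatorname{erf}\Big(\frac{\log M}{2\sqrt n}\Big)\Big|\le C\sqrt n,\qquad \mathcal P(n,M)\asymp\min\{n,\sqrt n\log M\}.$$

The upper bounds are attained by a data-dependent convex combination of the $g_j(Y)$.

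In particular, $\mathcal P(n,M)\sim\sqrt{n/\pi}\,\log M$ when $1\ll\log M\ll\sqrt n$.

**Theorem 2 (Lipschitz estimators).** Let $g_1,\dots,g_M$ be $L$-Lipschitz, with $L\ge1$.

(a) For each $\varepsilon\in(0,1]$ there is an explicit randomized estimator $\hat f$ such that, for all $f$,

$$\mathbb E\|\hat f-f\|^2\le(1+\varepsilon)R^*(f)+\frac{10L}{\varepsilon}\log M.$$

For every $x>0$, with probability at least $1-2e^{-x}$,

$$\|\hat f-f\|^2\le(1+\varepsilon)\min_j\|g_j(Y)-f\|^2+\frac{40L}{\varepsilon}(\log M+x).$$

(b) There is an explicit randomized estimator, with no parameter $\varepsilon$, such that for all $f$,

$$\mathbb E\|\hat f-f\|^2\le R^*+C\sqrt{LR^*\Lambda}+CL\Lambda,\qquad \Lambda=\log M+\log(2+R^*).$$

Averaging over the randomization preserves the risk bounds.

For a closed proper convex function $h$ and $\lambda>0$, the *convex-penalized fit* is

$$g_\lambda(y)=\operatorname*{argmin}_u\ \tfrac12\|y-u\|^2+\lambda h(u).$$

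It is 1-Lipschitz, so Theorem 2 applies to such fits with $L=1$.

**Theorem 3 (limits of Theorem 2).**

(a) For each $K\ge1$ there is $c_K>0$ with the following property. If $1\le L\le c_K\log M$, there are a dimension $n$ and $M$ estimators, all $L$-Lipschitz, such that every $g$ satisfies
$$\sup_f\{R(g,f)-KR^*(f)\}\ge cL\log M.$$

(b) For all large $n$ there are two convex-penalized fits such that every $g$ satisfies
$$\sup_f\{R(g,f)-R^*(f)\}\ge cn^{1/16}.$$

So no procedure extends the sharp affine inequality of [2] to convex-penalized fits.

**Theorem 4 (tuning).** For every closed proper convex $h$ and $\varepsilon\in(0,1]$, there is an explicit estimator $g$ such that, for all $f$,

$$R(g,f)\le(1+\varepsilon)\inf_{\lambda>0}R(g_\lambda,f)+\frac{10}{\varepsilon}\log(52n).$$

Conversely, for large $n$ there is an $h$ such that every estimator has risk at least $c\log n$ at some $f$ with $\inf_\lambda R(g_\lambda,f)\le2$.

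The choice $h(u)=\min\{\|\beta\|_1:\mathbb X\beta=u\}$ gives the Lasso. Its best prediction risk can therefore be matched in this sense with no assumption on the design, the number of covariates or the signal.

**Method and scope.** The upper bounds in Theorems 2 and 4 use $Q$-aggregation, as does [2]: minimizing a strongly convex criterion over the simplex leaves a negative quadratic term that absorbs the noise. In [2] the noise is a Gaussian chaos, which requires affine candidates. We replace that step by a fixed-point construction for Theorems 2 and 4, and use a minimax argument with a bound on the value of side information for Theorem 1.

The aggregate in Theorem 1 comes from a compactness argument and is not an efficient algorithm. For two 1-Lipschitz estimators and leading constant exactly 1, we show only that the price lies between $cn^{1/16}$ and $C\sqrt n$.

## 3. Preliminaries

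Let $\phi_t$ be the $N(0,tI_n)$ density, $\phi=\phi_1$, and $\Phi$ the standard normal distribution function. Let $S=\|\xi\|^2$, with density $\chi_n$. We use

$$\operatorname{Var}S=2n,\qquad s\chi_n(s)=n\chi_{n+2}(s),\qquad \sup_s\chi_n(s)\le C/\sqrt n\quad(n\ge2).$$

The second identity and the Berry–Esseen theorem give, for all $t$,

$$\big|\mathbb E[S\mathbf 1\{S\le n+t\}]-n\Phi(t/\sqrt{2n})\big|\le C\sqrt n.\tag{1}$$

If $7\le M\le n$ and $f_j=\frac12\sqrt{\log M}\,e_j$, Fano's inequality gives, for every $g$,

$$\max_{j\le M}R(g,f_j)\ge\tfrac1{16}\log M.\tag{2}$$

The next lemma is the argument of [2, Proposition 3.2]; see also [6]. For vectors $u_j$ and $\theta$ in the simplex, write $u_\theta=\sum_j\theta_ju_j$.

**Lemma 5.** Fix finitely many vectors $u_j$, positive weights $\pi_j$ summing to one, and $\beta\ge4v$. Let $z\sim N(f,vI_n)$, and let $\hat\theta$ minimize over the simplex

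$$H(\theta)=\|u_\theta-z\|^2+\frac12\sum_j\theta_j\|u_j-u_\theta\|^2+\beta\sum_j\theta_j\log\frac1{\pi_j}.$$

Then for every $k$,

$$\|u_{\hat\theta}-f\|^2\le\|u_k-f\|^2+\beta\log(1/\pi_k)+\beta T_k,\qquad\text{where }\mathbb Ee^{T_k}\le1.$$

*Proof.* For any vector $w$,
$$\sum_j\theta_j\|u_j-w\|^2=\|u_\theta-w\|^2+\sum_j\theta_j\|u_j-u_\theta\|^2.$$
Taking $w=z$ shows that $H$ is $\frac12\|u_\theta-z\|^2$ plus a linear function. Hence $H(e_k)\ge H(\hat\theta)+\frac12\|u_{\hat\theta}-u_k\|^2$. Expand this around $f$ and use the identity with $w=u_k$. This gives the stated inequality with

$$T_k=\max_j\Big\{\frac{2\langle z-f,u_j-u_k\rangle-\frac12\|u_j-u_k\|^2}{\beta}+\log\pi_j\Big\}.$$

Since $\beta\ge4v$, the exponential of the $j$th term has mean at most $\pi_j$. ∎

We also use the unpenalized version. If $\hat u$ is the projection of any $z$ on the convex hull of the $u_j$, then $\|u_k-z\|^2\ge\|\hat u-z\|^2+\|\hat u-u_k\|^2$. Therefore

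$$\|\hat u-f\|^2-\|u_k-f\|^2\le2\langle z-f,\hat u-u_k\rangle-\|\hat u-u_k\|^2.\tag{3}$$

## 4. Proof of Theorem 2

Let $Z_\tau=\tau Y+B^\circ_\tau$ for $0\le\tau\le1$, where $B^\circ$ is an independent Brownian bridge in $\mathbb R^n$. Then $Z_\tau-\tau f$ is a standard Brownian motion, equal to $\xi$ at time 1. This is a continuous form of sample cloning.

The next lemma shows that a Lipschitz estimator can be run on $Z_\tau$ while nearly keeping its full-data risk. The construction is modelled on the resolvent identity for monotone operators.

**Lemma 6.** Let $g$ be $L$-Lipschitz with $L\ge1$, let $0<a<1/L$, and put $\tau=(1-a)^2$. The equation

$$u=g\big(Z_\tau/\sqrt\tau+au\big)\tag{4}$$

has a unique solution. With $\eta=(Z_\tau-\tau f)/\sqrt\tau\sim N(0,I_n)$, it satisfies

$$\|u-f\|\le\frac{\|g(f+\eta)-f\|}{1-aL}.$$

*Proof.* The right side of (4) is a contraction in $u$. The argument of $g$ equals $f+\eta+a(u-f)$. Hence $\|u-f\|\le\|g(f+\eta)-f\|+aL\|u-f\|$. ∎

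**Part (a).** Take $a=\varepsilon/(4L)$, and let $u_j$ solve (4) for $g_j$. The vector $z=(Y-Z_\tau)/(1-\tau)$ is independent of $Z_\tau$ and has law $N(f,I_n/(1-\tau))$. Since $1-\tau\ge7a/4$, Lemma 5 applies conditionally on $Z_\tau$, with uniform weights and $\beta=10L/\varepsilon$. Set $\hat f=u_{\hat\theta}$.

By convexity and the values at the endpoints,

$$(1+\varepsilon/8)(1-\varepsilon/4)^{-2}\le1+\varepsilon\qquad(0\le\varepsilon\le1).\tag{5}$$

The risk bound follows from Lemmas 5 and 6, inequality (5), and $\mathbb ET_k\le0$.

For the deviation bound we use the Maurey–Pisier rotation argument. Write $1-a=\cos\vartheta$ with $0<\vartheta<\pi/2$, so that $\vartheta^2\le\pi^2a/4\le5a/2$. We can write $\eta=\xi_\vartheta$, where $\xi_\alpha=\xi\cos\alpha+\xi'\sin\alpha$ and $\xi'$ is an independent copy of $\xi$. For a smooth $L$-Lipschitz real function $F$,

$$F(\eta)-F(\xi)=\int_0^\vartheta\langle\nabla F(\xi_\alpha),\dot\xi_\alpha\rangle\,d\alpha.$$

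Here $\dot\xi_\alpha$ is standard normal and independent of $\xi_\alpha$. Jensen's inequality gives $\mathbb Ee^{t(F(\eta)-F(\xi))}\le e^{t^2L^2\vartheta^2/2}$. By approximation this holds without smoothness.

Put $t=x+\log M$. By union bounds, with probability at least $1-2e^{-x}$ we have, for all $k$,

$$T_k\le t,\qquad\|g_k(f+\eta)-f\|\le\|g_k(Y)-f\|+\sqrt{5L\varepsilon t/4}.$$

Use $(A+B)^2\le(1+\varepsilon/8)A^2+9B^2/\varepsilon$, Lemma 6 and (5). They give
$$\|u_k-f\|^2\le(1+\varepsilon)\|g_k(Y)-f\|^2+20Lt.$$
Lemma 5 adds at most $20Lt/\varepsilon$, which proves (a).

**Part (b).** Add the identity map to the dictionary. The claimed bound is increasing in $R^*$, so it suffices to prove it for this enlarged dictionary, for which $R^*\le n$.

Put $a_i=2^{-i}/(4L)$ and $\tau_i=(1-a_i)^2$. For $i=0,\dots,\lceil\log_2n\rceil$ in turn, apply Lemma 5 with

$$z=\frac{Z_{\tau_{i+1}}-Z_{\tau_i}}{\tau_{i+1}-\tau_i},\qquad\beta=20L2^i.$$

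This $\beta$ is admissible because $\tau_{i+1}-\tau_i\ge13a_i/16$. The candidates at stage $i$ are:

- the $M+1$ solutions of (4) with $a=a_i$, each with weight $4^{-i}/(M+1)$;
- for $i\ge1$, the output of stage $i-1$, with weight $1-4^{-i}$.

They depend only on $Z$ up to time $\tau_i$, so they are independent of $z$.

Stage $j\ge1$ increases the risk of the previous output by at most $-20L2^j\log(1-4^{-j})\le27L2^{-j}$. So for every stage $i$, the final output has risk at most

$$(1+2^{-i})R^*+20L2^i\log\big(4^i(M+1)\big)+27L.$$

Take the largest $i$ with $2^i\le\max\{1,\sqrt{R^*/(L\Lambda)}\}$. ∎

## 5. Proof of Theorem 4

**Upper bound.** Take $a=\varepsilon/4$ and $\tau=(1-a)^2$. Put $y^+=Z_\tau/\tau=f+\zeta$, so that $\|\zeta\|^2\le2\|\eta\|^2$. For $g=g_\lambda$, equation (4) says $(1-a)(y^+-u)\in\lambda\partial h(u)$. Its solution is $g_{\lambda/(1-a)}(y^+)$. It therefore lies in the closure $\mathcal U$ of the path $\{g_\lambda(y^+):\lambda>0\}$.

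Put $r(u)=\|y^+-u\|^2$. We claim that

$$\|u-u'\|^2\le|r(u)-r(u')|\qquad(u,u'\in\mathcal U).\tag{6}$$

Let $u,u'$ correspond to $\lambda<\lambda'$. Adding their optimality inequalities gives $h(u')\le h(u)$. Strong convexity gives
$$r(u')+2\lambda h(u')\ge r(u)+2\lambda h(u)+\|u-u'\|^2.$$
This proves (6) on the path, and hence on its closure.

Let $u_0$ minimize $r$ on $\mathcal U$. For $1\le k\le16n$, let $u_k$ maximize $r$ on $\{u\in\mathcal U:r(u)\le r(u_0)+k\}$. Aggregate $u_0,\dots,u_{16n}$ as in Theorem 2(a), and average over the randomization.

Take $u\in\mathcal U$ and put $t=r(u)-r(u_0)$. If $t\le16n$, then by (6) some $u_k$ is within distance 1 of $u$. If $t>16n$, then by (6),

$$\|u_0-f\|^2-\|u-f\|^2=-t+2\langle\zeta,u_0-u\rangle\le-t/2+2\|\zeta\|^2\le4(\|\eta\|^2-2n)_+.$$

The last quantity is at most $(\|\eta\|^2-n)^2/n$, which has mean 2. Apply these bounds to the solution of (4) for $g_\lambda$. By Lemma 6 and (5),

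$$\mathbb E\min_k\|u_k-f\|^2\le(1+\varepsilon)R(g_\lambda,f)+9/\varepsilon+2.$$

Lemma 5 adds $10\varepsilon^{-1}\log(16n+1)$. The total remainder is at most $10\varepsilon^{-1}\log(52n)$.

**Lower bound.** Let $M=\lfloor n^{1/5}\rfloor$, let $f_j$ be as in (2), and put $b_j=j/M$. Let $h$ be the convex conjugate of

$$h^*(v)=\max_{j\le M}\{\langle v,f_j\rangle+b_j\|v\|-b_j^2/2\}.$$

The fit $u=g_\lambda(Y)$ satisfies $u\in\partial h^*(v)$, where $v=(Y-u)/\lambda$. In particular $\|u\|\le1+\sqrt{\log M}$.

Take $f=f_k$ and $\lambda=\sqrt n/b_k$. For large $n$, with probability at least $1-1/n$, both $|\|\xi\|-\sqrt n|$ and $\max_j|\xi_j|$ are at most $\log n$. On this event the $j$th term in $h^*(v)$ equals, uniformly in $j$,

$$b_k^2/2-(b_j-b_k)^2/2+O(n^{-1/2}\log^2n).$$

Since $M^{-2}\ge n^{-2/5}$, only $j=k$ attains the maximum. Hence $\|u-f_k\|\le b_k\le1$. Off this event the loss is $O(\log n)$. So $R(g_\lambda,f_k)\le2$, and (2) completes the proof. ∎

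## 6. The upper bound in Theorem 1

Write $\ell=\log M$. We first bound the value of knowing which candidate is the right one.

**Proposition 7.** Let $(J,X)$ take finitely many values in $\{1,\dots,M\}\times\mathbb R^n$ and be independent of $\xi$. Put $Y=X+\xi$. Then

$$D:=\mathbb E\big\|\mathbb E[X\mid Y,J]-\mathbb E[X\mid Y]\big\|^2\le\Delta:=n\operatorname{erf}\Big(\frac{\ell}{2\sqrt n}\Big)+C\sqrt n.$$

*Proof.* Let $p$ be the density of $Y$. Put $\bar\xi=\mathbb E[\xi\mid Y]=-\nabla\log p(Y)$ and $\bar\xi_J=\mathbb E[\xi\mid Y,J]$.

For $j$ of positive probability let $V_j(y)=-\log\mathbb P(J=j\mid Y=y)$, and put $V=V_J(Y)$. Then $V\ge0$ and $\mathbb Ee^V\le M$. So $\mathbb P(V>\ell+t)\le e^{-t}$ and $\mathbb E(V-\ell)_+^2\le2$. The gradient $\nabla V_J(Y)=\bar\xi_J-\bar\xi$ is bounded, and

$$D=\mathbb E\|\bar\xi_J-\bar\xi\|^2=\mathbb E\langle\xi,\bar\xi_J-\bar\xi\rangle.$$

We split this expectation according to the value of $S$.

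*Step 1.* For every continuous $\psi:[0,\infty)\to[0,1]$,

$$\mathbb E\,\psi(S)\langle\xi,\bar\xi_J-\bar\xi\rangle\le\mathbb E[S\psi(S)]+3\sqrt{2n}.\tag{7}$$

First, $\langle\xi,\bar\xi_J\rangle\le\frac12(S+\mathbb E[S\mid Y,J])$ and $\mathbb E|S-n|\le\sqrt{2n}$. Hence
$$\mathbb E\,\psi(S)\langle\xi,\bar\xi_J\rangle\le\mathbb E[S\psi(S)]+2\sqrt{2n}.$$

Next define

$$\Psi(s)=\tfrac12\int_s^\infty\psi(t)e^{(s-t)/2}dt\in[0,1],\qquad q(y)=\mathbb E\big[\Psi(\|y-X\|^2)\phi(y-X)\big].$$

Then $0\le q\le p$, and $\nabla[\Psi(\|x\|^2)\phi(x)]=-x\psi(\|x\|^2)\phi(x)$. Write $\nabla^2$ for the Laplacian. Integration by parts, justified by Gaussian decay, gives

$$\mathbb E\,\psi(S)\langle\xi,\bar\xi\rangle=\int\langle\nabla q,\nabla\log p\rangle=\int q\,\frac{\|\nabla p\|^2}{p^2}-\int\frac qp\,\nabla^2p\ \ge\ -\int|\nabla^2p|.$$

Finally, $\int|\nabla^2p|\le\int|\nabla^2\phi|=\mathbb E|S-n|\le\sqrt{2n}$. This proves (7).

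*Step 2.* Let $k(s)=2s\chi_n(s)$, so that $k'(s)=(n-s)\chi_n(s)$. This function increases from 0 on $[0,n]$ and then decreases to 0. Choose $s_0<n<s_1$ with $s_1-s_0=2\ell$ and $k(s_0)=k(s_1)=:\kappa$. Put $I=[s_0,s_1]$. Let $\omega=\kappa/k$ on $I$ and $\omega=1$ elsewhere.

The function $\omega$ is Lipschitz with values in $[0,1]$. The expression $(s-n)\omega(s)-2s\omega'(s)$ vanishes inside $I$ and equals $s-n$ outside. Gaussian integration by parts, conditionally on $(J,X)$, gives

$$\begin{aligned}\mathbb E\,\omega(S)\langle\xi,\nabla V_J(Y)\rangle&=\mathbb E\big[V(S-n)\mathbf 1\{S\notin I\}\big]\\&\le\ell\,\mathbb E\big[(S-n)\mathbf 1\{S>s_1\}\big]+\mathbb E\big[(V-\ell)_+|S-n|\big]\\&\le\ell\kappa+2\sqrt n.\end{aligned}$$

*Step 3.* Apply (7) with $\psi=1-\omega$, for which

$$\mathbb E[S\psi(S)]=\tfrac12\int_I(k-\kappa)=\mathbb E[S\mathbf 1\{S\in I\}]-\ell\kappa.$$

Adding Step 2 gives $D\le\mathbb E[S\mathbf 1\{S\in I\}]+7\sqrt n$. The interval $I$ has length $2\ell$, so (1) yields
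$$D\le n\big(2\Phi(\ell/\sqrt{2n})-1\big)+C\sqrt n,$$
which is the claim. ∎

**From priors to all $f$.** Let $\Theta$ be the set of measurable maps from $\mathbb R^n$ to the simplex, and put $g_\theta(y)=\sum_j\theta_j(y)g_j(y)$. The set $\Theta$ is convex and weakly compact in $L^2(\phi;\mathbb R^M)$. The map $\theta\mapsto R(g_\theta,f)\in[0,\infty]$ is convex and, by Fatou's lemma, lower semicontinuous. It is therefore weakly lower semicontinuous.

We want one $\theta$ with $R(g_\theta,f)\le R(g_j,f)+\Delta$ for every pair $(j,f)$ of finite risk. By compactness it suffices to treat finitely many pairs $(j_i,f_i)$.

Give these pairs positive probabilities $p_i$, and let $(J,X)$ have this law. Put $m=\mathbb E[X\mid Y]$ and $m_J=\mathbb E[X\mid Y,J]$. Let $g_\theta(Y)$ be the projection of $m$ on the convex hull of the $g_j(Y)$, represented by the weights of least norm. Put $d=g_\theta(Y)-g_J(Y)$. By (3),

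$$\mathbb E\big[\|g_\theta(Y)-X\|^2-\|g_J(Y)-X\|^2\,\big|\,Y,J\big]\le2\langle m-m_J,d\rangle-\|d\|^2\le\|m-m_J\|^2.$$

The negative quadratic term has removed all dependence on the candidates. By Proposition 7,

$$\sum_ip_i\{R(g_\theta,f_i)-R(g_{j_i},f_i)\}\le\Delta.\tag{8}$$

Let $\mathcal K$ be the set of real vectors $v$ such that some $\theta$ has $R(g_\theta,f_i)-R(g_{j_i},f_i)\le v_i$ for all $i$. It is nonempty, closed, convex, bounded below and stable under increasing coordinates.

Suppose $(\Delta,\dots,\Delta)\notin\mathcal K$. Separation gives a probability vector $p$ with $\inf_{v\in\mathcal K}\langle p,v\rangle>\Delta$. Since $\mathcal K$ is bounded below, this persists after mixing $p$ with a small multiple of the uniform vector. That contradicts (8). Hence $\mathcal P(n,M)\le\Delta$. ∎

## 7. The lower bound in Theorem 1, and Theorem 3(a)

We use random infinite constellations near the capacity found by Poltyrev [17]; see [11] for their finite-dimensional behaviour. Each candidate decodes one constellation, while their union is too dense to decode as reliably.

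Assume $n\ge2$ and $\ell\le n$. Put $\rho=(2\pi)^{-n/2}e^{-(n-\ell)/2}$ and $r=\sqrt{n+\ell}$. Let $\mathcal C_1,\dots,\mathcal C_M$ be independent Poisson processes in $\mathbb R^n$ of intensity $\rho/M$, with union $\mathcal C$. For $0<w<r$ define

$$g_j(y)=y+\sum_{x\in\mathcal C_j}\psi_x(y)(x-y),$$

$$\psi_x(y)=\min\Big\{1,\ \frac{\big(\min\{r,\operatorname{dist}(y,\mathcal C_j\setminus\{x\})\}-\|y-x\|\big)_+}{w}\Big\}.$$

For fixed $j$, the sets $\{\psi_x>0\}$ are disjoint and lie within distance $r$ of their centres. Each $\psi_x$ is $(2/w)$-Lipschitz. Hence $g_j$ is $(1+2r/w)$-Lipschitz, and $\|g_j(y)-y\|\le r$.

**Risk of the right candidate.** Let $\bar R$ be the expected risk at $f=0$ of the estimator built from $\mathcal C_j\cup\{0\}$. Given $\xi$, the probability that $\mathcal C_j$ has a point within distance $r$ of $\xi$ is at most

$$(\rho/M)\operatorname{vol}(B_r)=2\chi_{n+2}(n+\ell)\le C/\sqrt n.$$

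In that case the loss is at most $2S+2r^2$. Otherwise the loss is at most $S$, and it is zero if $\|\xi\|\le r-w$. Thus

$$\bar R\le\mathbb E[S\mathbf 1\{S>(r-w)^2\}]+C\sqrt n.\tag{9}$$

**Reduction to a Bayes risk.** Suppose that for every realization of the dictionary, some $g$ satisfies $R(g,f)\le KR^*(f)+\Delta'$ for all $f$. We claim that

$$B:=\rho^{-1}\,\mathbb E\inf_u\sum_{x\in\mathcal C}\phi(x)\|x-u\|^2\le K\bar R+\Delta'.\tag{10}$$

For $x\in\mathcal C_j$, multiply the inequality $R(g,x)\le KR(g_j,x)+\Delta'$ by $\phi_t(x)$, and sum over $\mathcal C$. By Mecke's formula and translation invariance, the right side has mean $\rho(K\bar R+\Delta')$.

With $b=t/(1+t)$ we have $\phi_t(x)\phi(y-x)=\phi_{1+t}(y)\phi_b(x-by)$. So the left side is at least

$$\int\phi_{1+t}(y)\inf_u\sum_{x\in\mathcal C}\phi_b(x-by)\|x-u\|^2\,dy.$$

By stationarity this has mean $\mathbb E\inf_u\sum_x\phi_b(x)\|x-u\|^2$. Letting $t\to\infty$ and applying Fatou's lemma proves (10).

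**Bounding the Bayes risk.** We show that

$$B\ge\mathbb E[S\mathbf 1\{S>n-\ell\}]-C\sqrt n.\tag{11}$$

Put $A=\sum\phi(x)x$ and $N=\sum\phi(x)$, so that $\rho B=\rho n-\mathbb E[\|A\|^2/N]$. Call $x$ *far* if $\|x\|^2>n-\ell$, and let $A_1,N_1$ be the corresponding sums over far points. By Cauchy–Schwarz,

$$\frac{\|A\|^2}{N}\le\sum_{x\text{ not far}}\phi(x)\|x\|^2+\frac{\|A_1\|^2}{N_1}.$$

The first term has mean $\rho\,\mathbb E[S\mathbf 1\{S\le n-\ell\}]$. Given their norms, the points have independent uniform directions. So the second term has the same mean as $Q/N_1$, where $Q=\sum_{x\text{ far}}\phi(x)^2\|x\|^2$.

Now $\phi(x)=\rho e^{-(\|x\|^2-n+\ell)/2}$. The Poisson moment formulas and the density bounds of Section 3 give

$$\mathbb EN_1=\rho\,\mathbb P(S>n-\ell)\ge c\rho,\qquad\operatorname{Var}N_1=\rho\int_{\rm far}\phi^2\le\frac{C\rho^2}{\sqrt n},\qquad\mathbb EQ\le C\rho^2\sqrt n.$$

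Also $Q/N_1\le\sup_{x\text{ far}}\phi(x)\|x\|^2\le2\rho n$. By Chebyshev's inequality, $\mathbb P(N_1<\mathbb EN_1/2)\le C/\sqrt n$. Splitting on this event gives $\mathbb E[Q/N_1]\le C\rho\sqrt n$, which proves (11).

**End of the proof of Theorem 1.** Take $K=1$ and let $w\to0$. By (9)–(11) and (1),

$$\mathcal P(n,M)\ge\mathbb E[S\mathbf 1\{|S-n|\le\ell\}]-C\sqrt n\ge n\operatorname{erf}\big(\ell/(2\sqrt n)\big)-C\sqrt n.$$

The case $\ell>n$ follows by monotonicity in $M$. The case $n=1$ follows from $\mathcal P\ge0$.

This gives $\mathcal P(n,M)\ge c\min\{n,\sqrt n\log M\}$ once $n\ge n_0$ and $M\ge2^{k_0}$, for absolute constants $n_0,k_0$. Aggregating in pairs along a binary tree shows that $\mathcal P(n,2^{k_0})\le k_0\mathcal P(n,2)$, which covers smaller $M$. For $n<n_0$, two distinct constant estimators and a two-point testing bound give $\mathcal P\ge c$. ∎

**Proof of Theorem 3(a).** For $L<34$, use the constant estimators $f_j$ and (2).

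For $L\ge34$, take $n=\lfloor L\ell/17\rfloor\ge\ell$ and $w=\ell/(4r)$. The candidates have Lipschitz constant at most $1+16n/\ell\le L$, and $(r-w)^2\ge n+\ell/2$. Both $n$ and $\ell^2/n$ are at least $1/c_K$. So for small $c_K$, (1), (9) and (11) give $B-K\bar R\ge n/4$. By (10), some realization of the dictionary does not admit the remainder $\Delta'=n/5$. ∎

## 8. Proof of Theorem 3(b)

We use a rank-one matrix signal just below its detection threshold. The second-moment calculation is of the kind used in [16].

Let $d$ be the largest integer with $d(d+1)/2\le n$. Identify a subspace of $\mathbb R^n$ with the symmetric $d\times d$ matrices under the Frobenius norm. The signals lie in this subspace, and the candidates first project onto it. Put

$$b=\sqrt{d/2},\qquad\delta=d^{-1/4},\qquad s=1-\delta,\qquad z=s+1/s\ge2+\delta^2.$$

Define $\psi(x)=1/\max\{z-x,\delta^2/2\}$. This function is positive, nondecreasing and $4d$-Lipschitz, and $\psi^2\le4d$. The candidates are

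$$g_1(y)=0,\qquad g_2(y)=\frac1{8b}\psi(y/b),$$

where $\psi$ acts on eigenvalues. Both are 1-Lipschitz gradients of convex functions. By Moreau's characterization [10], every such map is a convex-penalized fit.

Let $X=bs\,uu^\top$, with $u$ uniform on the unit sphere. The matrix part of $\xi/b$ is a GOE matrix $W$ with off-diagonal variance $1/d$. Put $W'=W+s\,uu^\top$.

**Step 1: $g_2$ improves on zero at $X$.** The gain is

$$\Gamma:=\mathbb E\|X\|^2-\mathbb ER(g_2,X)=\frac s4\,\mathbb E\,u^\top\psi(W')u-\frac1{32d}\,\mathbb E\operatorname{tr}\psi(W')^2.$$

We show that $\Gamma\ge1/(10\delta)$ for large $d$.

Let $G(t)=(t-\sqrt{t^2-4})/2$, the integral of $(t-x)^{-1}$ under the semicircle law. Then $G(z)=s$ and $|G'(z)|=s^2/(1-s^2)\le1/(2\delta)$. At $z'=z-\delta^2/2$ we have $G(z')\le1$ and $|G'(z')|\le C/\delta$.

We use the following consequence of eigenvalue rigidity [9, Theorem 2.2]. For large $d$, with probability at least $1-d^{-2}$, every eigenvalue of $W$ is within $d^{-0.6}$ of the corresponding semicircle quantile.

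Consecutive quantiles are $O(d^{-2/3})$ apart. So on this event, the spectral distribution can be coupled to the semicircle law with displacement at most $2d^{-0.6}=o(\delta^2)$. For $t\in\{z,z'\}$ it follows that $t-W$ is positive definite and

$$\tfrac1d\operatorname{tr}(t-W)^{-2}=(1+o(1))|G'(t)|,\qquad\tfrac1d\operatorname{tr}(t-W)^{-1}=G(t)+O(d^{-0.6}/\delta)=G(t)+o(\delta).$$

For fixed symmetric $A$, the variable $u^\top Au$ has mean $\operatorname{tr}A/d$ and variance at most $2\operatorname{tr}A^2/d^2$. For $A=(t-W)^{-1}$ this variance is $O(\delta^3)$. Hence, with probability $1-o(1)$,
$$u^\top(t-W)^{-1}u=G(t)+o(\delta)\qquad\text{for }t=z,z'.$$

In particular $s\,u^\top(z'-W)^{-1}u<1$. So $z'-W'$ is positive definite and $\psi(W')=(z-W')^{-1}$. The Sherman–Morrison formula gives

$$u^\top\psi(W')u=\frac{s+o(\delta)}{1-s^2+o(\delta)}=\frac{1+o(1)}{2\delta}.$$

Since $\psi\ge0$, we get $\mathbb E\,u^\top\psi(W')u\ge(1-o(1))/(2\delta)$.

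By interlacing and monotonicity, $\operatorname{tr}\psi(W')^2\le\operatorname{tr}\psi(W)^2+4d$. Using $\psi^2\le4d$ off the rigidity event, we get $d^{-1}\mathbb E\operatorname{tr}\psi(W')^2\le(1+o(1))/(2\delta)$. Therefore $\Gamma\ge(7/64-o(1))/\delta\ge1/(10\delta)$.

**Step 2: no estimator keeps this gain and does well at zero.** Put $A(y)=\mathbb E_X[Xe^{\langle X,y\rangle-\|X\|^2/2}]$. Let $X'$ be an independent copy of $X$, and put $q=\langle X,X'\rangle=s^2d\langle u,u'\rangle^2/2$. The moments of $d\langle u,u'\rangle^2$ are at most those of a $\chi^2_1$ variable. Hence

$$\mathbb E\|A(\xi)\|^2=\mathbb E[qe^q]\le\frac{s^2}{2}(1-s^2)^{-3/2}\le\tfrac12\delta^{-3/2}.$$

Let $f=X$ with probability $p\le1/2$, and $f=0$ otherwise. Then $\mathbb ER^*(f)\le p(\mathbb E\|X\|^2-\Gamma)$. We may assume $R(g,0)<\infty$. A change of measure gives

$$\begin{aligned}\mathbb ER(g,f)&\ge p\,\mathbb E\|X\|^2+(1-p)\mathbb E\|g(\xi)\|^2-2p\,\mathbb E\langle g(\xi),A(\xi)\rangle\\&\ge p\,\mathbb E\|X\|^2-p^2\delta^{-3/2}.\end{aligned}$$

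With $p=\sqrt\delta/20$,

$$\sup_f\{R(g,f)-R^*(f)\}\ge\frac{p}{10\delta}-p^2\delta^{-3/2}=\frac{d^{1/8}}{400}\ge cn^{1/16}.\qquad∎$$

## References

The standard Gaussian concentration and information inequalities used above can be found in [5].

1. Y. Baraud, C. Giraud, S. Huet. Estimator selection in the Gaussian setting. *Ann. Inst. H. Poincaré Probab. Statist.*, 2014.
2. P. C. Bellec. Optimal bounds for aggregation of affine estimators. *Ann. Statist.*, 2018. arXiv:1410.0346.
3. P. C. Bellec, D. Yang. The cost-free nature of optimally tuning Tikhonov regularizers and other ordered smoothers. arXiv:1905.12517.
4. P. C. Bellec, C.-H. Zhang. Second order Stein: SURE for SURE and other applications in high-dimensional inference. *Ann. Statist.*, 2021. arXiv:1811.04121.
5. S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities*. Oxford, 2013.
6. D. Dai, P. Rigollet, T. Zhang. Deviation optimal learning using greedy $Q$-aggregation. *Ann. Statist.*, 2012.
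7. D. Dai, P. Rigollet, L. Xia, T. Zhang. Aggregation of affine estimators. *Electron. J. Stat.*, 2014.
8. A. Dalalyan, J. Salmon. Sharp oracle inequalities for aggregation of affine estimators. *Ann. Statist.*, 2012.
9. L. Erdős, H.-T. Yau, J. Yin. Rigidity of eigenvalues of generalized Wigner matrices. *Adv. Math.*, 2012.
10. J.-J. Moreau. Proximité et dualité dans un espace hilbertien. *Bull. Soc. Math. France*, 1965.
11. A. Ingber, R. Zamir, M. Feder. Finite-dimensional infinite constellations. *IEEE Trans. Inform. Theory*, 2013.
12. G. Leung, A. Barron. Information theory and mixing least-squares regressions. *IEEE Trans. Inform. Theory*, 2006.
13. L. Miolane, A. Montanari. The distribution of the Lasso: uniform control over sparse balls and adaptive parameter tuning. arXiv:1811.01212.
14. A. Nemirovski. *Topics in Non-parametric Statistics*. Saint-Flour lecture notes, 2000.
15. J. Peng. Optimal rates for aggregation of affine estimators. arXiv:2609.07166, 2026.
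16. A. Perry, A. Wein, A. Bandeira, A. Moitra. Optimality and sub-optimality of PCA I: spiked random matrix models. *Ann. Statist.*, 2018.
17. G. Poltyrev. On coding without restrictions for the AWGN channel. *IEEE Trans. Inform. Theory*, 1994.
18. P. Rigollet. Kullback–Leibler aggregation and misspecified generalized linear models. *Ann. Statist.*, 2012.
19. A. Tsybakov. Aggregation and minimax optimality in high-dimensional estimation. *Proc. ICM*, 2014.
20. Assumption-lean shrinkage and model averaging for spatial parameters. arXiv:2606.12324, 2026.
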